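\documentclass[twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathbf{M}}

\title{A Uniqueness Theorem for Gluing Minimal Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Let $X$ be a compact special Lagrangian submanifold of dimension $m\geq3$ in a Calabi--Yau manifold, immersed with transverse double points. Under suitable conditions the double points can be replaced by Lawlor necks~\cite{Lawlor}; this is the gluing construction of Butscher~\cite{Butscher}, D.~Lee~\cite{DLee}, Y.~Lee~\cite{YLee} and Joyce~\cite{Joyce}. Imagi~\cite[Theorem~6.1]{Imagi} proves that the result is unique up to translation when $X$ consists of two flat $3$-tori in a flat $6$-torus, and treats other Calabi--Yau manifolds in~\cite{Imagi2}. His competitors are assumed to be smooth, special Lagrangian, close to the given neck near the double point, and close to $X$ elsewhere.

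We allow as competitors all stationary integral cycles. There are two main results.
\begin{itemize}
\item Every stationary cycle weakly close to $X$ is a smooth immersed submanifold with special Lagrangian components. This holds for every nearby Calabi--Yau structure whose K\"ahler class vanishes on $X$; see Theorem~\ref{CY}.
\item For two flat tori meeting at one point, no closeness assumption is needed. For every flat metric near one at which gluing occurs, the stationary cycles of nearly least mass in the homology class of $X$ are the translates of $X$ and of at most one connected sum; see Theorem~\ref{tori}.
\end{itemize}
One might hope that the connected sum remains the only minimizer, up to translation, for all flat metrics in which $X$ is not minimizing. Proposition~\ref{example} shows that this is false for every $m\geq3$.

The key step is Theorem~\ref{key}, a uniqueness theorem for gluing in any Riemannian manifold and any codimension, with no calibration. It is stated in Section~\ref{statement}. Section~\ref{first} identifies the possible necks, Section~\ref{second} describes how they form, and Section~\ref{proof} completes the proof. Section~\ref{main} contains the main results.

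The uniqueness of Lawlor necks in $\C^m$ is due to Imagi, Joyce and Oliveira dos Santos~\cite{IJO} among smooth exact special Lagrangians. After work of J.~Lee~\cite{JLee}, it was extended to stationary cycles by Li and Wang~\cite{LW}, whose theorem we use. Section~\ref{second} follows the scheme of Simon~\cite{Simon} and Imagi~\cite{Imagi,Imagi3}. Since our cones are planes, a linear decay estimate in the spirit of Allard and Almgren~\cite{AA} replaces the calibration and the \L ojasiewicz inequality. Blow-up shows only that a stationary cycle near $X$ is approximately special Lagrangian. That it is exactly so comes from Propositions~\ref{identity} and~\ref{Hardy}. For minimal surfaces, identities like the one in Proposition~\ref{identity} go back to Wolfson~\cite{Wolfson}.

\section{Statement of Theorem~\ref{key}}
\label{statement}
Throughout, $m\geq3$. A \emph{cycle} is an $m$-dimensional locally integral current $T$ without boundary. We write $|T|$, $\|T\|$, $\M(T)$ for its varifold, weight measure and mass, and call $T$ \emph{stationary} if $|T|$ is. The second fundamental form of a submanifold is denoted by $h$.

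Let $P_1$, $P_2$ be oriented $m$-planes in $\R^n$ with $P_1\cap P_2=\{0\}$. The space $W=P_1\oplus P_2$ can be identified isometrically with $\C^m$ so that
\begin{equation}
\label{normal form}
\begin{gathered}
P_1=\R^m,\qquad P_2=-\diag(e^{i\alpha_1},\dots,e^{i\alpha_m})\R^m,\\
0<\alpha_1\leq\dots\leq\alpha_m\leq\pi-\alpha_{m-1},
\end{gathered}
\end{equation}
where the minus sign reverses the orientation. The angles depend only on the pair, and continuously. Set $\alpha=\alpha_1+\dots+\alpha_m$. Nance~\cite{Nance} and Lawlor~\cite{Lawlor} prove that $P_1+P_2$ is area-minimizing if and only if $\alpha\geq\pi$. Let $z_l=x_l+iy_l$ be the coordinates on $\C^m$, let $\omega_0$ be the K\"ahler form, and let $\Omega_0=dz_1\wedge\dots\wedge dz_m$.

Suppose $\alpha=\pi$. For $c_1,\dots,c_m>0$ set
\[
\psi_l(t)=\int_{-\infty}^t\frac{c_l|\tau|\,d\tau}{(1+c_l\tau^2)\sqrt{\prod_b(1+c_b\tau^2)-1}},\qquad
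z_l(t)=e^{i\psi_l(t)}\sqrt{c_l^{-1}+t^2}.
\]
There is a choice of $(c_l)$, unique up to a common factor, with $\psi_l(\infty)=\alpha_l$ for all $l$. The \emph{Lawlor neck}
\begin{equation}
\label{neck}
L=\{(z_1(t)x_1,\dots,z_m(t)x_m): t\in\R,\ x\in\Sp^{m-1}\}
\end{equation}
is an embedded copy of $\R\times\Sp^{m-1}$ calibrated by $\re\Omega_0$. Its ends are graphs over $P_1$, $P_2$ of maps $u$ with $D^lu=O(|x|^{1-m-l})$; see \cite{Lawlor} and \cite[Example~3.9]{IJO}. We fix the scale of $L$ by $\max|h|=1$. Then $L$ depends only on the oriented planes. Indeed, any two of the angles have sum less than $\pi$, so two identifications \eqref{normal form} differ by an element of $SO(m)$ commuting with $\diag(\alpha_l)$; and equal angles have equal $c_l$.

Let $(N,g)$ be a compact Riemannian manifold of dimension $n$. Let $\iota:\Sigma\to N$ be a minimal immersion of a closed oriented $m$-manifold, possibly disconnected, and let $X$ be the cycle which it defines. We assume:
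\begin{itemize}
\item[(H)] $\iota$ is one-to-one except over finitely many double points, at each of which the two tangent planes satisfy $P_1\cap P_2=\{0\}$ and $\alpha\geq\pi$.
\end{itemize}
The inequality is automatic if $X$ is calibrated. We write $(g_k,T_k)\to(g,X)$ if $g_k\to g$ smoothly, $T_k\to X$ weakly, and $\M(T_k)\to\M(X)$. Closeness of pairs refers to this convergence, which is metrizable.

Let $\mathcal K$ be the space of normal Jacobi fields of $\iota$. Fix small disjoint balls $B_p$ about the double points $p$, such that restriction to $\Sigma_0=\Sigma\setminus\iota^{-1}(\bigcup B_p)$ is one-to-one on $\mathcal K$. If a cycle $T$ is, outside the balls, the graph of a small normal field over $X$, let $\Pi(T)\in\mathcal K$ be the $L^2(\Sigma_0)$-projection of that field. If $T\cap B_p$ is an embedded copy of $\R\times\Sp^{m-1}$, we say that $T$ \emph{has a neck} at $p$, of size $s_p(T)=1/\sup_{T\cap B_p}|h|$. Otherwise we set $s_p(T)=0$.

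\begin{theorem}
\label{key}
Suppose $X$ satisfies \textup{(H)}. Let $T$, $T'$ be cycles stationary for a metric $g'$, with $(g',T)$ and $(g',T')$ sufficiently close to $(g,X)$. Then the following hold:
\begin{itemize}
\item[(i)] $T$ is a smooth immersed submanifold of multiplicity one, and is a normal graph over $X$ outside the balls. In each $B_p$, either $T$ consists of two discs, graphical over the sheets of $X$, or $\alpha=\pi$ and $T$ has a neck.
\item[(ii)] If $\Pi(T)=\Pi(T')$ and $s_p(T)=s_p(T')$ for every $p$, then $T=T'$.
\end{itemize}
\end{theorem}

\section{First Lemma for Theorem~\ref{key}: Lemma~\ref{bubble}}
\label{first}
\begin{theorem}[Li and Wang]
\label{LiWang}
Suppose $\alpha=\pi$.
\begin{itemize}
\item[(i)] A stationary cycle in $W$ whose blow-downs converge to $P_1+P_2$, as currents and as varifolds, is a translate of $P_1+P_2$ or of $sL$ for some $s>0$.
\item[(ii)] The quadratic form $Q=\sum_l(y_l^2\cot\alpha_l-x_ly_l)$ has non-negative trace on every plane calibrated by $\re\Omega_0$. The trace is zero exactly on $P_1$ and $P_2$.
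\end{itemize}
\end{theorem}
\begin{proof}
See \cite[Theorem~1.1 and Lemma~3.1]{LW}.
\end{proof}

We need (i) in any codimension, and also for $\alpha>\pi$, a case which \cite{LW} leaves to a later paper. The first half of the following proof adapts an argument of J.~Lee~\cite[Theorem~3.5]{JLee}.

\begin{lemma}
\label{bubble}
Suppose $\alpha\geq\pi$. Let $T$ be a stationary cycle in $\R^n$ which, outside a compact set, is the sum of the graphs of maps $u_j$ from $P_j$ to $P_j^\perp$, $j=1,2$, with $|u_j|+|x||Du_j|=O(|x|^{1/2})$. Then either $T$ is the sum of a translate of $P_1$ and a translate of $P_2$, or $\alpha=\pi$ and $T$ is a translate of some $sL$. Every constant calibration on $W$ which calibrates $P_1$ and $P_2$ calibrates $T$.
\end{lemma}
\begin{proof}
By the usual asymptotic analysis \cite[Theorem~3.3]{JLee}, there are constants $b_j$ with $|u_j-b_j|+|x||Du_j|=O(|x|^{2-m})$. After a translation, $b_1=0$ and $b_2\perp W$. By the maximum principle, $T$ lies in $W\oplus\R b_2$. Let $f$ be the coordinate in the direction of $b_2$, with $f=0$ if $b_2=0$.

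Let $\phi$ be a constant calibration on $W$ which calibrates both planes; one exists by \cite{Nance}. Extend it to $\R^n$ by the orthogonal projection onto $W$, and regard that projection also as a vector field $Y$. Then $\operatorname{div}_TY=m-|\nabla^Tf|^2$ and $d(Y\lrcorner\phi)=m\phi$. Let $T_R$ be $T$ cut off at radius $R$ on each end, with outer conormal $\mu$. Stationarity and Stokes' theorem give
\begin{equation}
\label{Pohozaev}
\int\bigl(m-|\nabla^Tf|^2-m\phi(\vec T)\bigr)\,d\|T_R\|
=\int_{\partial T_R}\langle Y,\mu\rangle-\int_{\partial T_R}Y\lrcorner\phi .
\end{equation}
Since $\phi$ attains its maximum on the Grassmannian at $P_j$, the two boundary integrands differ by $O(R|Du_j|^2+|Y^\perp||Du_j|)$. Here $|Y^\perp|=O(R^{2-m})$, so the right-hand side is $O(R^{2-m})$. On the other hand,
\[
\phi(\vec T)\leq(1-|\nabla^Tf|^2)^{1/2}\leq1-\tfrac12|\nabla^Tf|^2,
\]
so the integrand on the left of \eqref{Pohozaev} is at least $(m/2-1)|\nabla^Tf|^2$. Hence $\nabla^Tf=0$, and $\phi$ calibrates $T$.

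If $b_2\neq0$, it follows that the restrictions of $|T|$ to $\{f<|b_2|/2\}$ and to its complement are stationary. Each has density one at infinity, so is a plane. If $b_2=0$ and $\alpha=\pi$, Theorem~\ref{LiWang}(i) applies.

Suppose $b_2=0$ and $\alpha>\pi$. We first find unit imaginary quaternions $q_1,\dots,q_m$, not all parallel, with
\begin{equation}
\label{polygon}
e^{\alpha_1q_1}\cdots e^{\alpha_mq_m}=-1.
\end{equation}
The first $m-1$ factors describe a walk on $\Sp^3$ from $1$ with steps of lengths $\alpha_1,\dots,\alpha_{m-1}$. We need it to end at distance $\alpha_m$ from $-1$. A walk in a punctured open ball can remain there as long as the steps do not exceed the radius: step towards the centre, turning slightly if necessary to miss it. By going straight, the walk can enter the ball of radius $\alpha_m$ about $-1$, because $\alpha>\pi$. By turning back at the second step, it can enter the ball of radius $\alpha_{m-1}\leq\pi-\alpha_m$ about $1$. So the final distance from $-1$ takes values on both sides of $\alpha_m$. The tuples which are not all parallel form a dense connected subset of $(\Sp^2)^{m-1}$, and \eqref{polygon} follows.

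The form $\phi=\re\bigl((dx_1+q_1dy_1)\wedge\dots\wedge(dx_m+q_mdy_m)\bigr)$ has comass one \cite{Nance}, \cite[Chapter~7]{Harvey}. It calibrates both planes by \eqref{polygon}, and hence calibrates $T$. On the plane $y=Bx$, the area element minus $\phi$ equals
\[
\tfrac12\Bigl|\sum_aB_{aa}q_a\Bigr|^2+\tfrac12\sum_{a<b}|B_{ab}q_a-B_{ba}q_b|^2+O(|B|^3).
\]
For each $a$ choose $b$ with $q_b\neq\pm q_a$. The components of $u=u_1$ then satisfy $|\partial_bu^a|\leq C|Du|^{3/2}$. Suppose $Du=O(|x|^{-\gamma})$ with $\gamma\geq2$. Integration along half-lines parallel to the $x_b$-axis gives $u=O(|x|^{1-3\gamma/2})$, and elliptic estimates give $Du=O(|x|^{-3\gamma/2})$. Thus $u$ and its derivatives decay faster than every power. The Kelvin transform of $u$ therefore solves an elliptic equation with smooth coefficients and vanishes to infinite order at $0$. By Aronszajn's theorem~\cite{Aronszajn}, $u=0$.

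The singular set of the minimizing cycle $T$ has dimension at most $m-2$ \cite{Almgren}, so it does not disconnect $P_1$. By analytic continuation the support of $T$ contains $P_1$. Finally, $|T|-|P_1|$ is a stationary integral varifold of density one at infinity, so is a plane.
\end{proof}

\section{Second Lemma for Theorem~\ref{key}: Lemma~\ref{structure}}
\label{second}
\begin{proposition}
\label{decay}
There exist $\epsilon_0,C_0>0$, depending only on $m$ and $l$, with the following property. Let $v$ be a $C^2$ map from $\{r_0<r<r_1\}\subset\R^m$ to $\R^l$, where $r=|x|$ and $r_0>0$. Let $a$ be a continuous symmetric matrix function with $|a-I|\leq\epsilon_0$, and set $E=(r_0/r)^{1/2}+(r/r_1)^{1/2}$. If
\[
r|Dv|\leq K,\qquad r^2|a\cdot D^2v|\leq\epsilon_0r|Dv|+KE
\]
for a constant $K$, then $r|Dv|\leq C_0KE$.
\end{proposition}
\begin{proof}
Otherwise there are maps $v_k$ satisfying the hypotheses with $K=1$ and $\epsilon_0=1/k$, for which $K_k=\sup r|Dv_k|/E\to\infty$. Choose $x_k$ at which this ratio exceeds $K_k/2$. Then $E(x_k)\to0$, so the domains of the maps
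\[
\tilde v_k(x)=\frac{v_k(|x_k|x)-v_k(x_k)}{K_kE(x_k)}
\]
exhaust $\R^m\setminus\{0\}$. They satisfy $r|D\tilde v_k|\leq\max\{r^{1/2},r^{-1/2}\}$. By interior $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$ to a non-constant harmonic map with the same bound. This is impossible, since non-constant homogeneous harmonic functions on $\R^m\setminus\{0\}$ have degree at least $1$ or at most $2-m\leq-1$.
\end{proof}

Let $\pi_j$ be the orthogonal projection onto $P_j$. From now on,
\[
r(x)=\max\{|\pi_1x|,|\pi_2x|,|x|/2\},\qquad A(b,b')=\{x\in\R^n:b<r(x)<b'\}.
\]
Thus $r=|\pi_jx|$ in a conical neighbourhood of $P_j$. A cycle is \emph{$\kappa$-graphical} on $A(b,b')$ if there it is the sum of the graphs of maps $u_j:P_j\cap A(b,b')\to P_j^\perp$ with $|u_j|/r+|Du_j|\leq\kappa$. We fix a small $\kappa>0$, depending only on the planes and on $\epsilon_0$.

\begin{proposition}
\label{extension}
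For every $\epsilon>0$ there exists $\eta\in(0,1/2)$ such that the following holds. Let $T$ be a cycle in $\{|x|<20\}$, stationary for a metric $\eta$-close in $C^4$ to the Euclidean one. Suppose its density ratios at $0$ lie in $[2-2\eta,2+2\eta]$ for all radii in $[1/10,10]$, and that it is $\kappa$-graphical on $A(1,2)$. Then on $A(1/2,2)$ it is the sum of two graphs, of maps $\epsilon$-close in $C^2$ to linear maps.
\end{proposition}
\begin{proof}
Take a sequence of such cycles with $\eta\to0$, and a varifold limit. By the monotonicity formula, the limit agrees with a cone on $\{1/10<|x|<10\}$. On $A(1,2)$ it consists of two disjoint graphs of multiplicity one and slope at most $\kappa$. The cone is therefore the sum of two stationary cones of density at most $1+C\kappa$. By Allard's regularity theorem~\cite{Allard}, these are planes and the convergence is $C^2$ on the closure of $A(1/2,2)$.
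\end{proof}

Near a double point $p$ we use coordinates in which $p=0$ and $g$ is Euclidean at $0$. If $g_k\to g$, a $g_k$-minimal graph of small slope satisfies a system
\begin{equation}
\label{MSS}
a(x,u,Du)\cdot D^2u=b(x,u,Du),
\end{equation}
where $a$ is the inverse of the induced metric. The derivatives of $a$ and $b$ are bounded independently of $k$.

\begin{lemma}
\label{structure}
Let $T_k$ be $g_k$-stationary cycles with $(g_k,T_k)\to(g,X)$. Then $T_k\to X$ smoothly, with multiplicity one, away from the double points. Along a subsequence, one of the following holds at each double point $p$:
\begin{itemize}
\item[(a)] near $p$, $T_k$ is the sum of two discs converging smoothly to the sheets of $X$;
\item[(b)] $\alpha=\pi$, and there are $y_k\to0$, $s_k\to0$ such that $(T_k-y_k)/s_k\to L$ smoothly on compact sets. Moreover, for some constants $R_0$, $\rho$, $C$, the cycle $T_k-y_k$ is $3\kappa$-graphical on $A(R_0s_k,\rho)$, and each of the two maps satisfies
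\begin{equation}
\label{annulus}
r|D^2u|\leq CE_k,\qquad |u|/r+|Du|\leq CE_k+o(1),
\end{equation}
where $E_k=(s_k/r)^{1/2}+r^{1/2}$, and $o(1)\to0$ uniformly as $k\to\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
Convergence of the masses gives $\|T_k\|\to\|X\|$. The first assertion follows from monotonicity and Allard's theorem.

Choose $\epsilon\ll\kappa$, then $\eta$ by Proposition~\ref{extension}, and then $\rho\ll\min\{\epsilon,\eta\}$. Let $\Theta_k(y,t)$ be $e^{\Lambda t}$ times the density ratio of $T_k$ in the geodesic ball of centre $y$ and radius $t$. Here $\Lambda$ is a constant for which $\Theta_k$ is non-decreasing in small $t$. Set
\[
\delta_k=\inf\{t>0:\Theta_k(y,t)\geq2-\eta\text{ for some $y$ with }r(y)\leq\rho\}.
\]
Then $\delta_k\to0$. By compactness and monotonicity there is $y_k$ with $\Theta_k(y_k,t)\geq2-\eta$ for $\delta_k<t\leq10\rho$. At any limit of $y_k$ the density of $X$ is at least $2-\eta$, so $y_k\to0$. For large $k$, therefore, $\Theta_k(y_k,10\rho)\leq2+\eta$, and $T_k-y_k$ is $\epsilon$-graphical on $A(\rho,2\rho)$.

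Suppose $T_k-y_k$ is $\kappa$-graphical on $A(t,2\rho)$, where $10\delta_k<t\leq\rho$. Apply Proposition~\ref{extension} at all scales in $[t,\rho]$. The graphs extend to $A(t/2,2\rho)$, with
\[
|Du|\leq2\kappa,\qquad r|D^2u|+|u-x\cdot Du|/r\leq C\epsilon.
\]
In this paragraph $C$ is independent of $\epsilon$, $\rho$, $t$, $k$. Differentiating \eqref{MSS}, we find that $v=Du$ satisfies $r^2|a\cdot D^2v|\leq C\epsilon r|Dv|+Cr^2$. Proposition~\ref{decay} gives
\begin{equation}
\label{curvature}
r|D^2u|\leq C\epsilon\bigl((t/r)^{1/2}+(r/\rho)^{1/2}\bigr).
\end{equation}
By integration, $Du$ has oscillation at most $C\epsilon$. Hence $T_k-y_k$ is $C\epsilon$-graphical on $A(t/2,2\rho)$, and $C\epsilon\leq\kappa$. By induction it is $\kappa$-graphical on $A(10\delta_k,2\rho)$, and \eqref{curvature} holds there with $t=10\delta_k$.

If $\delta_k=0$ along a subsequence, the two graphs extend over the origin as stationary $C^1$ graphs of small slope. Allard's theorem, applied to each, gives (a).

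Suppose $\delta_k>0$, and put $s_k=\delta_k$ for the moment. Let $B_k$ be the value of $Du$ at a point with $r=\delta_k^{1/2}$. Integrating \eqref{curvature} gives $|Du-B_k|\leq CE_k$. Comparison with $X$ at a fixed small radius $r$ gives $\limsup|B_k|\leq Cr^{1/2}$, so $B_k\to0$. One more integration proves \eqref{annulus}.

A subsequence of $(T_k-y_k)/\delta_k$ converges to a cycle $T_\infty$, and as varifolds to a stationary integral varifold $V$. By \eqref{annulus}, both are given near infinity by two graphs as in Lemma~\ref{bubble}. If $V$ has a point of density at least $2$, it is a cone about that point, hence a translate of $|P_1|+|P_2|$. In every case $V$ has multiplicity one almost everywhere. Near points of density one the convergence is smooth, so $V=|T_\infty|$. Thus Lemma~\ref{bubble} applies to $T_\infty$.

If $T_\infty$ consisted of two planes with a common point, we would have $\Theta_k(y'_k,\delta_k/2)\to2$ for some $y'_k\to0$, contrary to the definition of $\delta_k$. If it consists of two disjoint planes, the convergence is smooth. The graphs then extend over the hole with small slope, and (a) holds as before. Otherwise $T_\infty$ is a translate of some $sL$. Moving $y_k$ by $O(\delta_k)$ and taking $s_k=s\delta_k$ gives (b), since these changes preserve \eqref{annulus} for large $R_0$.
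\end{proof}

For large $k$ we regard $T_k$ as an abstract manifold immersed in $N$. Given a large $R$, we divide it into \emph{inner regions} $r(x-y_k)\leq Rs_k$, \emph{middle regions} $Rs_k\leq r(x-y_k)\leq1/R$, one of each for every neck, and the remaining \emph{outer region}. On the middle regions $E_k\leq2R^{-1/2}$. Set $w_k=s_k+r(x-y_k)$ in each $B_p$ containing a neck, and $w_k=1$ elsewhere. Lemma~\ref{structure} gives
\begin{equation}
\label{weight}
\begin{aligned}
w_k(1+|h|)&\leq C&&\text{on }T_k,\\
w_k(1+|h|)&\leq CR^{-1/2}&&\text{on the middle regions.}
\end{aligned}
\end{equation}
In case (b), therefore, the supremum defining $s_p(T_k)$ is attained in the inner region for some fixed $R$, and $s_p(T_k)/s_k\to1$.

\section{Proof of Theorem~\ref{key}}
\label{proof}
Part (i) follows from Lemma~\ref{structure}. For part (ii) we begin with two linear facts about $L$.

\begin{proposition}
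\label{forms}
Let $\sigma$ be a closed and coclosed form on $L$ such that $\sigma/(1+r)$ and $\nabla\sigma$ are in $L^2$. If $\sigma$ is an exact $2$-form, then $\sigma=0$. If $\sigma$ is a $1$-form, it is a multiple of $(x\lrcorner\omega_0)|_L$.
\end{proposition}
\begin{proof}
We first show that $\sigma\in L^2$. Cut $\sigma$ off to one end, and regard the result as a form $\tau$ on $\R^m$. The metric of the end differs from the Euclidean one by $O(r^{-2m})$, with corresponding bounds on derivatives. So the Euclidean operator $d+d^*$ sends $\tau$ into $L^1\cap L^2$. The inverse of its symbol is locally square-integrable because $m\geq3$. By the Fourier transform, $\tau$ is the sum of an $L^2$ form and a polynomial. The polynomial vanishes because $\tau/(1+r)\in L^2$.

Let $\sigma=d\beta$ be a $2$-form. On $L_R=L\cap A(R,2R)$ it has a primitive $\beta_R$ with $\|\beta_R\|_{L^2}\leq CR\|\sigma\|_{L^2(L_R)}$, by scaling. The form $\beta-\beta_R$ is exact, since $H^1(L_R;\R)=0$. Let $\chi$ be a cut-off function equal to $1$ on $\{r\leq R\}$, with $d\chi$ supported in $L_R$ and $|d\chi|\leq C/R$. Then
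\[
\int_L\chi|\sigma|^2=\Bigl|\int_Ld\chi\wedge\beta_R\wedge*\sigma\Bigr|\leq C\|\sigma\|_{L^2(L_R)}^2\to0 .
\]

Let $\sigma$ be a $1$-form. Then $\sigma=df$ with $f$ harmonic. Elliptic estimates give $|\sigma|=O(r^{-m/2})$, so $f$ has a limit on each end. By the maximum principle the difference of the limits determines $\sigma$. These forms therefore span at most a line. That line contains $(x\lrcorner\omega_0)|_L\neq0$, because dilation preserves the special Lagrangian condition.
\end{proof}

\begin{corollary}
\label{Jacobi}
A Jacobi field $\zeta$ on $L\subset\R^n$ which tends to zero at infinity is a multiple of $x^\perp$.
\end{corollary}
\begin{proof}
The components of $\zeta$ in $W^\perp$ are harmonic, so vanish. By McLean's formula~\cite{McLean}, $\sigma=(\zeta\lrcorner\omega_0)|_L$ is annihilated by the Hodge Laplacian. Also $\Delta|\zeta|\geq-Cr^{-2m-2}$ weakly on the ends. Comparison with $r^{-\gamma}$, $\gamma=m-9/4$, and elliptic estimates give $|\sigma|+r|\nabla\sigma|=O(r^{-\gamma})$. Since $2\gamma>m-2$, integration by parts shows that $\sigma$ is closed and coclosed, and Proposition~\ref{forms} applies.
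\end{proof}

\begin{proposition}
\label{comparison}
Let $T_k\neq T_k'$ be $g_k$-stationary cycles, both converging to $X$ as in Lemma~\ref{structure}, with $\Pi(T_k)=\Pi(T_k')$. Suppose they have necks at the same points, and that $s_p(T_k')/s_p(T_k)\to1$ at each of them. Then, along a subsequence, there are a neck and non-zero numbers $\epsilon_k\to0$ such that, at this neck,
\[
(T_k'-y_k)/s_k\quad\text{and}\quad(1+\epsilon_k)(T_k-y_k)/s_k
\]
are at $C^2$-distance $o(|\epsilon_k|)$ on every compact set.
\end{proposition}
\begin{proof}
We pass to subsequences freely. At each neck we may use the same $s_k$ for both cycles. The centres $y_k$, $y_k'$ may however be far apart in comparison with $s_k$. Put $t_{k,p}=y_k'-y_k$. If $t_{k,p}=o(s_k)$, replace $y_k'$ by $y_k$. We may thus assume that at each neck
\begin{equation}
\label{dichotomy}
t_{k,p}=0\text{ for all }k,\qquad\text{or}\qquad\inf_k|t_{k,p}|/s_k>0.
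\end{equation}
Let $\chi_p$ be a cut-off function supported in $B_p$ and equal to $1$ on $\{r\leq2\rho\}$. Let $\Psi_k$ be the diffeomorphism equal to $x\mapsto x+\chi_p(x)t_{k,p}$ in these balls and to the identity elsewhere. Then $T_k''=\Psi_k^{-1}(T_k')$ is minimal for $\Psi_k^*g_k$. This metric differs from $g_k$ by $O(\sum_p|t_{k,p}|)$ in every $C^l$.

The necks of $T_k$ and $T_k''$ have the same centres and scales. Applying Lemma~\ref{structure} in the three kinds of region, we see that $T_k''$ is the graph over $T_k$ of a normal field $\nu_k$ with
\begin{equation}
\label{small}
\sup\bigl(|\nu_k|/w_k+|\nabla\nu_k|\bigr)\to0.
\end{equation}
Set
\[
\lambda_k=\sup|\nu_k|+\sum_p|t_{k,p}|>0,\qquad t_p=\lim t_{k,p}/\lambda_k,\qquad Z=\sum_p\chi_pt_p .
\]
On a ball of radius comparable to $w_k$, write both submanifolds as graphs over one plane and subtract their equations \eqref{MSS}. After rescaling the ball, the difference solves a linear elliptic system with uniformly smooth coefficients and right-hand side $O(w_k\lambda_k)$ in every $C^l$. Schauder estimates give
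\begin{equation}
\label{Schauder}
w_k^l|\nabla^l\nu_k|\leq C_l\lambda_k .
\end{equation}

On each rescaled neck, therefore, $\nu_k/\lambda_k$ converges smoothly to a bounded Jacobi field $\zeta_p$ on $L$. Away from the necks it converges to a bounded normal field $\xi$ on $\Sigma$ minus finitely many points. There $T_k'$ is the graph over $T_k$ of $\lambda_k(\xi+Z^\perp+o(1))$. Both cycles are $g_k$-minimal, so $\xi+Z^\perp$ is a Jacobi field. Being bounded, it extends to an element of $\mathcal K$. Since $\Pi(T_k)=\Pi(T_k')$, we obtain $\xi=-Z^\perp$.

Next we match these limits. On the annulus at $p$, let $u$, $u''$ be the maps describing $T_k$, $T_k''$ over $P_j$, and put $v=u''-u$. By \eqref{MSS}, \eqref{annulus} and \eqref{Schauder}, on $\{2R_0s_k<r<\rho/2\}$ we have $r|Dv|\leq C\lambda_k$ and
\[
r^2|a\cdot D^2v|\leq Cr^2(1+|D^2u''|)(|Dv|+\lambda_k)\leq C\lambda_kE_k .
\]
Proposition~\ref{decay} gives $r|Dv|\leq C\lambda_kE_k$, so that
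\begin{equation}
\label{oscillation}
\operatorname{osc}\{v(x):Rs_k\leq r\leq1/R\}\leq C\lambda_kR^{-1/2}.
\end{equation}
Let $k\to\infty$ and then $R\to\infty$. It follows that $\zeta_p$ has a limit on the end over $P_j$, equal to the limit of $\xi$ at $p$ on the corresponding sheet. This limit is $-(t_p-\pi_jt_p)$.

In the second case of \eqref{dichotomy}, \eqref{small} gives $\nu_k=o(s_k)=o(\lambda_k)$ on the inner region. Hence $\zeta_p=0$, and $t_p\in P_1\cap P_2=\{0\}$. Thus $t_p=0$ in both cases. Consequently $\xi=0$, and $\zeta_p=c_px^\perp$ for constants $c_p$, by Corollary~\ref{Jacobi}.

If every $c_p$ vanished, \eqref{oscillation} would give $\sup|\nu_k|=o(\lambda_k)$, contrary to the definition of $\lambda_k$. So $c_p\neq0$ for some $p$. At this neck $t_{k,p}=0$, and $T_k''=T_k'$ in $B_p$. The numbers $\epsilon_k=c_p\lambda_k/s_k$ tend to zero by \eqref{small}. The rescaled $T_k'$ is the graph over the rescaled $T_k$ of $\epsilon_k(x^\perp+o(1))$, which proves the proposition.
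\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}\textup{(ii)}]
If the statement fails, there are sequences as in Proposition~\ref{comparison} with $s_p(T_k)=s_p(T_k')$ for all $p$. Consider the neck provided by that proposition. The rescaled metrics converge smoothly to the Euclidean metric. Dilation by $1+\epsilon_k$ therefore multiplies them by $(1+\epsilon_k)^2$, up to an error $o(|\epsilon_k|)$ in $C^1_{\rm loc}$. After rescaling, both maxima of $|h|$ are attained in a fixed compact set. Hence $s_p(T_k')/s_p(T_k)=1+\epsilon_k+o(|\epsilon_k|)\neq1$, a contradiction.
\end{proof}

\section{The Main Results}
\label{main}
A Calabi--Yau structure $(g,\omega,\Omega)$ on a $2m$-manifold consists of a K\"ahler metric, its K\"ahler form, and a parallel $(m,0)$-form of the same norm as $\Omega_0$. Following Harvey and Lawson~\cite{HL}, a cycle is \emph{special Lagrangian of phase $\theta$} if $\re(e^{-i\theta}\Omega)$ calibrates it.

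\begin{theorem}
\label{CY}
Let $(N,g,\omega,\Omega)$ be a compact Calabi--Yau manifold of complex dimension $m\geq3$. Let $X$ be given by a special Lagrangian immersion $\iota:\Sigma\to N$ of phase $0$, with $\Sigma$ closed, whose only multiple points are transverse double points. Let $(g',\omega',\Omega')$ be a Calabi--Yau structure sufficiently $C^\infty$-close to $(g,\omega,\Omega)$, with $[\iota^*\omega']=0$ in $H^2(\Sigma;\R)$. Let $T$, $T'$ be $g'$-stationary cycles sufficiently close to $X$.
\begin{itemize}
\item[(i)] $T$ is a smooth immersed submanifold, and each of its components is special Lagrangian, of some phase, for $(g',\omega',\Omega')$.
\item[(ii)] Suppose $X=X_1+X_2$, where $X_1$, $X_2$ are connected, embedded, and meet at one point. If $T$ has a neck, then
\[
\int_{X_1}\im(e^{-i\theta}\Omega')>0,\qquad\text{where }\theta=\arg\int_X\Omega'.
\]
If $T$, $T'$ both have necks and $\Pi(T)=\Pi(T')$, then $T=T'$.
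\end{itemize}
\end{theorem}

In (ii) nothing is assumed about the sizes of the necks, and $\Pi$ takes values in $\mathcal K\cong H^1(X_1;\R)\oplus H^1(X_2;\R)$; see \cite{McLean}.

Let $\T_1$, $\T_2$ be oriented $m$-dimensional subtori of $\T^{2m}=\R^{2m}/\mathbb Z^{2m}$ which meet at exactly one point. By a flat metric we mean a translation-invariant one. For a flat metric $g$, let $\alpha(g)$ be the angle sum of the two tangent planes. The identification \eqref{normal form} extends $g$ to a Calabi--Yau structure for which $\T_1$, $\T_2$ are special Lagrangian of phases $0$ and $\alpha(g)-\pi$.

\begin{theorem}
\label{tori}
Let $m\geq3$, let $X=\T_1+\T_2$, and let $g_0$ be a flat metric with $\alpha(g_0)=\pi$. Then there exists $\epsilon>0$ such that, for every flat metric $g$ with $|g-g_0|<\epsilon$, the $g$-stationary cycles homologous to $X$ of mass less than $\M_g(X)+\epsilon$ are exactly the following:
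\begin{itemize}
\item[(i)] the translates of $X$;
\item[(ii)] if $\alpha(g)<\pi$, the translates of one embedded special Lagrangian submanifold $M_g$, diffeomorphic to $\T_1\#\T_2$.
\end{itemize}
In particular, the cycle of least mass homologous to $X$ is unique up to translation.
\end{theorem}

Theorem~\ref{tori} contains \cite[Theorem~6.1]{Imagi}, where $m=3$ and the competitors are calibrated and homologous to $X$. The proof also produces $M_g$, without a gluing construction.

Theorem~\ref{CY} rests on the following two propositions.

\begin{proposition}
\label{identity}
Let $M$ be an oriented minimal $m$-submanifold of a Calabi--Yau manifold of complex dimension $m$. Suppose $\sigma=\omega|_M$ satisfies $|\sigma|\leq1/2$. Let $\theta$ be the argument of $\Omega|_M$ divided by the volume form. Then
\begin{equation}
\label{first order}
|d\theta+d^*\sigma|\leq C(m)\,|h|\,|\sigma|^2 .
\end{equation}
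\end{proposition}
\begin{proof}
Let $J$ be the complex structure, and let $(e_a)$ be an oriented orthonormal frame of $M$, parallel at the point considered. From $\sigma_{ab}=\langle Je_a,e_b\rangle$ we get
\[
\nabla_c\sigma_{ab}=\langle Jh_{ca},e_b\rangle+\langle Je_a,h_{cb}\rangle .
\]
Since $M$ is minimal, $(d^*\sigma)_b=-\sum_a\langle h_{ab},Je_a\rangle$.

The $e_a$ form a complex basis of the ambient tangent space, so we may write $h_{ab}=\sum_c(U_{ab}^c+V_{ab}^cJ)e_c$ with real coefficients. Differentiating $\Omega(e_1,\dots,e_m)$ gives $d\theta(e_b)=\sum_aV_{ab}^a$. As $h_{ab}$ is normal to $M$, we have $U_{ab}^c=-\sum_lV_{ab}^l\sigma_{lc}$. Therefore
\[
\langle h_{ab},Je_c\rangle=V_{ab}^c+\sum_lU_{ab}^l\sigma_{cl}=V_{ab}^c+O(|h||\sigma|^2).
\]
Putting $c=a$ and summing proves \eqref{first order}.
\end{proof}

\begin{proposition}
\label{Hardy}
Let $T_k$ satisfy the conclusion of Lemma~\ref{structure}. Then there exists $C$ such that, for all large $k$ and every exact $2$-form $\sigma$ on $T_k$,
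\[
\|\sigma/w_k\|_{L^2}\leq C\|d^*\sigma\|_{L^2}.
\]
\end{proposition}
\begin{proof}
Otherwise, along a subsequence, there are exact $\sigma_k$ with $\|\sigma_k/w_k\|_{L^2}=1$ and $\|d^*\sigma_k\|_{L^2}\to0$. The Bochner formula and the Gauss equation give
\begin{equation}
\label{Bochner}
\|\nabla\sigma_k\|_{L^2}^2\leq\|d^*\sigma_k\|_{L^2}^2+C\int_{T_k}(1+|h|^2)|\sigma_k|^2,
\end{equation}
which is bounded by \eqref{weight}. The norms of $\sigma_k/w_k$ and $\nabla\sigma_k$ scale in the same way. By Rellich's theorem, a subsequence converges in $L^2_{\rm loc}$ on $\Sigma$ minus the points over the necks. It also converges on each copy of $L$, after the rescaling which preserves these norms. The limits are closed and coclosed. They are exact by Poincar\'e duality, since they pair to zero with every compactly supported closed form.

The limits on $L$ vanish by Proposition~\ref{forms}. The limit on $\Sigma$ is in $L^2$, and points have zero capacity, so it extends to a harmonic form on $\Sigma$. As $m\geq3$, restriction to the complement of a finite set is one-to-one on $H^2(\Sigma;\R)$. So this limit vanishes too.

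Thus $\int|\sigma_k|^2/w_k^2\to0$ on the inner and outer regions, for every $R$. By \eqref{weight}, the middle regions contribute at most $C/R$ to the integral in \eqref{Bochner}. Hence $\|\nabla\sigma_k\|_{L^2}\to0$.

On each graph over $P_j\cap A(R_0s_k,\rho)$ take a compactly supported function $\chi$, equal to $1$ for $2R_0s_k\leq r\leq\rho/2$, with $|d\chi|\leq C/r$. Hardy's inequality in $\R^m$, applied to $\chi|\sigma_k|$, gives
\[
\int\frac{\chi^2|\sigma_k|^2}{w_k^2}\leq C\|\nabla\sigma_k\|_{L^2}^2+C\int_{\{d\chi\neq0\}}\frac{|\sigma_k|^2}{w_k^2}\to0 .
\]
Therefore $\|\sigma_k/w_k\|_{L^2}\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CY}]
Since $X$ is calibrated, it satisfies (H). It suffices to prove the assertions for large $k$, given structures $(g_k,\omega_k,\Omega_k)\to(g,\omega,\Omega)$ and cycles $T_k$, $T_k'$ satisfying the conclusion of Lemma~\ref{structure}.

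(i) Put $\sigma_k=\omega_k|_{T_k}$. For large $k$, $T_k$ lies in a fixed neighbourhood $U$ which deformation retracts onto $\iota(\Sigma)$. Identifying finitely many pairs of points does not change $H^2$, so $H^2(U;\R)\cong H^2(\Sigma;\R)$. Hence $\omega_k$ is exact on $U$, and $\sigma_k$ is exact.

By the last sentence of Lemma~\ref{bubble}, each limiting neck is calibrated by $\re\Omega|_p$, and so is Lagrangian. So are $X$ and its tangent planes. Lemma~\ref{structure} thus gives $\sup|\sigma_k|\to0$. The forms $d\theta$ and $d^*\sigma_k$ are orthogonal in $L^2(T_k)$. By \eqref{first order}, \eqref{weight} and Proposition~\ref{Hardy},
\[
\|d\theta\|_{L^2}+\|d^*\sigma_k\|_{L^2}
\leq C\sup|\sigma_k|\,\|\sigma_k/w_k\|_{L^2}
\leq C\sup|\sigma_k|\,\|d^*\sigma_k\|_{L^2}.
\]
For large $k$ this forces $d\theta=0$ and $d^*\sigma_k=0$. Being exact, $\sigma_k$ vanishes. This proves (i).

(ii) The cycle $T_k$ is connected and homologous to $X$, so its phase is $\theta_k=\arg\int_X\Omega_k$, which tends to $0$. The closed form $\Upsilon_k=\im(e^{-i\theta_k}\Omega_k)$ vanishes on $T_k$.

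The sphere $\{t=0\}$ in \eqref{neck} bounds the solid ellipsoid $D$ which is the image of the unit ball of $\R^m$ under $\diag(z_l(0))$. With this orientation $D$ caps off the half $\{t\leq0\}$ of $L$, which is asymptotic to $P_1$. We choose the identification \eqref{normal form} so that $\Omega|_p=\Omega_0$; this fixes the numbering of $X_1$, $X_2$, as explained in Remark~\ref{numbering} below. Since $\sum_l\psi_l(0)=\pi/2$, we have $\int_D\im\Omega_0=\Vol(D)$.

Choose discs $D_k$ with boundary on $T_k$ such that $(D_k-y_k)/s_k\to D$ smoothly. The part of $T_k$ on the side of $X_1$, capped off by $D_k$, is homologous to $X_1$. Therefore
\begin{equation}
\label{flux}
\int_{X_1}\Upsilon_k=\int_{D_k}\Upsilon_k=\bigl(\Vol(D)+o(1)\bigr)s_p(T_k)^m>0 .
\end{equation}
If $T_k'$ also has a neck, \eqref{flux} holds for it too, with the same left-hand side. Hence $s_p(T_k')/s_p(T_k)\to1$. Suppose $\Pi(T_k)=\Pi(T_k')$ but $T_k\neq T_k'$. By Proposition~\ref{comparison} we may choose the discs $D_k'$ for $T_k'$ so that, after rescaling, they are $o(|\epsilon_k|)$-close in $C^1$ to the dilates of $D_k$ by $1+\epsilon_k$. The rescaled $\Upsilon_k$ converge smoothly to a constant form, so
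\[
\int_{D_k'}\Upsilon_k=\bigl(1+m\epsilon_k+o(|\epsilon_k|)\bigr)\int_{D_k}\Upsilon_k .
\]
This contradicts the first equality of \eqref{flux}.
\end{proof}

\begin{remark}
\label{numbering}
The sign in Theorem~\ref{CY}(ii) refers to the following numbering of the sheets. A transverse special Lagrangian pair is $SU(m)$-equivalent to the unoriented planes $\R^m$, $\diag(e^{i\beta_l})\R^m$, with $0<\beta_l<\pi$ and $\sum\beta_l\in\pi\mathbb Z$. Up to order, each $\beta_l$ is $\alpha_l$ or $\pi-\alpha_l$. If $\alpha=\pi$, the same alternative must hold for all $l$, and exchanging the planes exchanges the alternatives. We number the sheets so that $\beta_l=\alpha_l$. For the tori of Theorem~\ref{tori} this is the numbering already chosen.
\end{remark}

For Theorem~\ref{tori} we need to know all minimizers for $g_0$.

\begin{proposition}
\label{wall}
In the situation of Theorem~\ref{tori}, a cycle $T$ homologous to $X$ with $\M_{g_0}(T)\leq\M_{g_0}(X)$ is a translate of $X$.
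\end{proposition}
\begin{proof}
The form $\re\Omega_0$ calibrates $X$, and hence $T$. Write the quadratic form of Theorem~\ref{LiWang}(ii) as $Q(x)=\langle Sx,x\rangle$ with $S$ symmetric. Define a constant $m$-form by
\[
\psi(e_1,\dots,e_m)=\sum_a\re\Omega_0(e_1,\dots,Se_a,\dots,e_m).
\]
If $(e_a)$ is an oriented orthonormal basis of a calibrated plane, the normal part of $Se_a$ contributes nothing. The value of $\psi$ is then the trace of $Q$ on that plane. Since $T(\psi)=X(\psi)=0$, Theorem~\ref{LiWang}(ii) shows that $T=T^1+T^2$, where the oriented tangent plane of $T^j$ is $P_j$ almost everywhere.

Test $\partial T=0$ with $f\beta$, where $f$ is a function and $\beta$ is a product of $m-1$ constant $1$-forms vanishing on $P_2$. The part $T^2$ contributes nothing, and we find that $\|T^1\|$ is invariant under $\T_1$. Being integer rectifiable of finite mass, $T^1$ is a finite sum of translates of $\T_1$. The same holds for $T^2$ and $\T_2$. The homology class allows exactly one translate of each. Their sum is a translate of $X$, because $P_1\oplus P_2=\R^{2m}$.
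\end{proof}

\begin{proof}[Proof of Theorem~\ref{tori}]
Let $g_k\to g_0$ be flat metrics. Let $T_k$, $T_k'$ be $g_k$-stationary cycles homologous to $X$, of mass at most $\M_{g_k}(X)+o(1)$. Along a subsequence, the Calabi--Yau structures given by \eqref{normal form} converge to one for $g_0$. By the compactness theorem of Federer and Fleming~\cite{FF} and Proposition~\ref{wall}, we may also assume after translations that $T_k,T_k'\to X$. The masses converge by lower semicontinuity.

Here $\mathcal K=P_1^\perp\oplus P_2^\perp$ consists of parallel fields, and $t\mapsto\Pi(X+t)$ is a linear isomorphism near $t=0$. The continuous maps $t\mapsto\Pi(T_k'+t)$ converge to it uniformly near $0$. By a degree argument, there are $t_k\to0$ with $\Pi(T_k'+t_k)=\Pi(T_k)$.

Let $k$ be large. If $T_k$ has no neck, take $T_k'=X$; Theorem~\ref{key} gives $T_k=X+t_k$. If $T_k$ has a neck, it is an embedded connected sum by Theorem~\ref{key}, and special Lagrangian by Theorem~\ref{CY}(i). Its phase lies between $0$ and $\alpha(g_k)-\pi$, and is negative by Theorem~\ref{CY}(ii). Hence $\alpha(g_k)<\pi$. If $T_k'$ also has a neck, Theorem~\ref{CY}(ii) gives $T_k=T_k'+t_k$. It follows that for small $\epsilon$ there are no cycles other than those listed.

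It remains to show that $M_g$ exists when $\alpha(g)<\pi$. By \cite{FF} there is a cycle of least $g$-mass homologous to $X$, and it is stationary. By Lawlor's theorem $X$ is not minimizing, so this cycle is not a translate of $X$. It is therefore of the second kind.
\end{proof}

The submanifold $M_g$ appears on the side $\alpha<\pi$. The next proposition shows that its uniqueness does not extend to that whole side, nor to any part of it defined by the angles alone.

\begin{proposition}
\label{example}
Let $m\geq3$, and let $0<\alpha_1\leq\dots\leq\alpha_m$ have sum $\alpha<\pi$. Then there is a flat metric with these angles for which the cycles of least mass homologous to $\T_1+\T_2$ include a family of special Lagrangian cycles of dimension $m^2>2m$.
\end{proposition}
\begin{proof}
For $0\leq l\leq m$, let $v_l$ be the point of argument $\alpha_1+\dots+\alpha_l$ on the segment from $1$ to $e^{i\alpha}$. Set $\tau_l=v_l/v_{l-1}$. In $\C/(\mathbb Z+\mathbb Z\tau_l)$ let $a_l$, $b_l$, $c_l$ be oriented closed geodesics through $0$ with periods $1$, $\tau_l$, $1-\tau_l$. As $\T_1$ and $\T_2$ meet once, we can identify $\T^{2m}$ with the product of these elliptic curves so that $\T_1=a_1\times\dots\times a_m$ and $\T_2=-b_1\times\dots\times b_m$. The product metric has the required angles. Consider the flat Lagrangian tori
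\[
C_l=b_1\times\dots\times b_{l-1}\times c_l\times a_{l+1}\times\dots\times a_m .
\]
Since $[c_l]=[a_l]-[b_l]$, the sum $\sum_l[C_l]$ telescopes to $[\T_1]+[\T_2]$. The periods $\int_{C_l}\Omega_0=v_{l-1}-v_l$ all have the same argument. So every sum $\sum_l(C_l+t_l)$ of translates is special Lagrangian, and has least mass in its class. Each summand moves in an $m$-dimensional family.
\end{proof}

\begin{remark}
Closeness as varifolds is not enough in Theorem~\ref{CY}. Let $g\to g_0$ through flat metrics with $\alpha_m=\pi/2$ and $\alpha(g)<\pi$. The reflection $z_m\mapsto\bar z_m$ fixes $P_1$ and reverses the orientation of $P_2$, so Theorem~\ref{tori} applies also to $\T_1-\T_2$. It gives embedded minimal submanifolds converging to $|X|$. Their necks are modelled on the reflection of $L$. This is not Lagrangian, because $dx_m\wedge dy_m$ does not vanish on $L$.
\end{remark}

\begin{remark}
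We have not determined the exact set of flat metrics for which the minimizer is unique up to translation. It contains a neighbourhood of $\{\alpha=\pi\}$ by Theorem~\ref{tori}, and omits the metrics of Proposition~\ref{example}. Our arguments also use that $X$ has multiplicity one, and say nothing about higher multiplicities.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Allard} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).
\bibitem{Almgren} F. J. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{Aronszajn} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957).
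\bibitem{Butscher} A. Butscher, \emph{Regularizing a singular special Lagrangian variety}, Comm. Anal. Geom. 12 (2004).
\bibitem{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
\bibitem{Harvey} F. R. Harvey, \emph{Spinors and calibrations}, Academic Press, 1990.
\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
\bibitem{Imagi} Y. Imagi, \emph{A uniqueness theorem for gluing special Lagrangian submanifolds}, arXiv:1102.2546, version of February 2011.
\bibitem{Imagi2} Y. Imagi, \emph{A uniqueness theorem for gluing special Lagrangian submanifolds}, preprint Kyoto-Math 2011-10.
\bibitem{Imagi3} Y. Imagi, \emph{Surjectivity of a gluing construction in special Lagrangian geometry}, arXiv:1112.4309.
\bibitem{IJO} Y. Imagi, D. Joyce and J. Oliveira dos Santos, \emph{Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$}, Duke Math. J. 165 (2016).
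\bibitem{Joyce} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. 63 (2003).
\bibitem{Lawlor} G. Lawlor, \emph{The angle criterion}, Invent. Math. 95 (1989).
\bibitem{DLee} D. A. Lee, \emph{Connected sums of special Lagrangian submanifolds}, Comm. Anal. Geom. 12 (2004).
\bibitem{JLee} J. Lee, \emph{Stationary integral cycles asymptotic to a pair of oriented $n$-planes in $\R^{2n}$}, arXiv:2610.37816.
\bibitem{YLee} Y.-I. Lee, \emph{Embedded special Lagrangian submanifolds in Calabi--Yau manifolds}, Comm. Anal. Geom. 11 (2003).
\bibitem{LW} X. Li and Z. Wang, \emph{Stationary integral cycles asymptotic to a pair of transverse oriented $n$-planes at infinity}, arXiv:2611.14410.
\bibitem{McLean} R. C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998).
\bibitem{Nance} D. Nance, \emph{Sufficient conditions for a pair of $n$-planes to be area-minimizing}, Math. Ann. 279 (1987).
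\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Wolfson} J. G. Wolfson, \emph{Minimal surfaces in K\"ahler surfaces and Ricci curvature}, J. Differential Geom. 29 (1989).
\end{thebibliography}

\end{document}
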